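\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[DIV=11]{typearea}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{hypothesis*}{Hypothesis}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rel}{\operatorname{rel}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\Gap}{\mathrm{GapLCS}}

\title{Tight Trade-offs for Approximating LCS and\\ Alignment Distance over Multiple Sequences}
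\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the longest common subsequence (LCS) and its complement, the alignment distance, of $m$ strings of length $n$ can be approximated in time $n^{\alpha m}$ for $\alpha<1$. Let the LCS have length $\lambda n$ and put $\theta=1-\lambda$. In time $n^{m/2+O(1)}$, Das and Saha found a common subsequence of length $\frac{\lambda^2n}{2+\epsilon}$ and approximated the alignment distance within a factor $2-\frac{3\theta}{16}+\epsilon$. They left open whether the factor $2$ given by the triangle inequality can be beaten on all inputs. We improve both results and prove matching conditional lower bounds.
\begin{itemize}
\item For every integer $c\ge2$, in time $\tilde O_m(n^{\lceil (m-1)/c\rceil+1})$ we find a common subsequence of length $(1-\epsilon)\lambda^cn$ and approximate the alignment distance within a factor $\frac{1-(1-\theta)^c}{\theta}+\epsilon$. For $c=2$ this factor is $2-\theta+\epsilon$.
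\item These guarantees are optimal for every constant $\lambda$, unless satisfiability of branching programs can be decided exponentially faster than by exhaustive search. For every real $\gamma>1$, distinguishing LCS length $\lambda n$ from $\lambda^\gamma n$ then has time complexity $n^{m/\lfloor\gamma\rfloor\pm O_\gamma(1)}$, and so does $\gamma$-approximating the alignment distance. In particular, a $(2-\epsilon)$-approximation needs time $n^{m-O_\epsilon(1)}$.
\item Under the same hypothesis, any factor below $9/8$ needs time $n^{m-1-o(1)}$ for every $m\ge3$. So three strings admit no strongly subquadratic approximation scheme.
\end{itemize}
\end{abstract}

\section{Introduction}

An alignment of $m$ strings $s_1,\dots,s_m$ of length $n$ selects a subsequence common to all of them. One may maximize the number of aligned symbols, whose optimum is the length $\cL$ of the longest common subsequence (LCS). One may also minimize the number of unaligned symbols per string, whose optimum is the alignment distance $\cA=n-\cL$. When $m$ is part of the input, LCS is NP-hard~\cite{Mai78} and hard to approximate~\cite{JL95,BCK20}. For fixed $m$, dynamic programming takes time $O(n^m)$, and a polynomially faster exact algorithm would yield faster satisfiability algorithms~\cite{ABV15,AHVW16}.

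For two strings, approximation helps a great deal. Edit distance has constant-factor approximations in subquadratic~\cite{CDGKS18} and in near-linear time~\cite{AN20}, and an LCS of length $\lambda n$ can be approximated within a factor polynomial in $\lambda$ in subquadratic time~\cite{RSSS19}. Mao and Rubinstein~\cite{MR26} gave approximation schemes for both problems that save a superpolylogarithmic factor, and an almost-linear approximation scheme for edit distance has been announced~\cite{Ope26a}.

For more strings, the baseline is to form $c$ groups that share $s_1$, align each group exactly, and delete from $s_1$ whatever any group deletes. This approximates $\cA$ within a factor $c$ in time $n^{m/c+O(1)}$. Das and Saha~\cite{DS21} obtained the first improvements, which to our knowledge are still the best. Write $\cL=\lambda n$ and $\cA=\theta n$. They find a common subsequence of length $\frac{\lambda^2n}{2+\epsilon}$ in time $\tilde O_m(n^{\lfloor m/2\rfloor+1})$. They approximate $\cA$ within $2-\frac{3\theta}{16}+\epsilon$ in time $\tilde O_m(n^{\lfloor m/2\rfloor+2})$, and within $c(1-\frac{3\theta}{32}+\epsilon)$ in time $\tilde O_m(n^{\lceil m/c\rceil+2})$. They also obtain a constant below $2$ for all $\theta$ when one string is pseudorandom. The question they single out is whether this \emph{triangle inequality barrier} can be broken on arbitrary inputs in time $O(n^{\alpha m})$ for some $\alpha<1$.

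\paragraph*{Contributions}
\begin{description}[leftmargin=0pt]
\item[A Longer Common Subsequence.]
We remove the loss of a factor $2$ in the same running time, and we extend the result to any number of groups.

\begin{theorem}\label{thm:lcs}
Let $2\le c<m$ be integers and let $\epsilon\in(0,1)$. There is a deterministic algorithm that, given $m$ strings of length $n$ with $\cL=\lambda n$, returns a common subsequence of length at least $(1-\epsilon)\lambda^cn$ in time $\tilde O_m(\epsilon^{-5}n^{\lceil (m-1)/c\rceil+1})$.
\end{theorem}

\item[A Better Factor for Alignment Distance.]
The same algorithm improves both the factor and the running time for alignment distance.

\begin{theorem}\label{thm:align}
Let $2\le c<m$ be integers and let $\epsilon\in(0,1)$. There is a deterministic algorithm that, given $m$ strings of length $n$ with $\cA=\theta n>0$, returns an alignment whose cost is within a factor $\frac{1-(1-\theta)^c}{\theta}+\epsilon$ of $\cA$ in time $\tilde O_m(\epsilon^{-10}n^{\lceil (m-1)/c\rceil+1})$.
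\end{theorem}

The factor is at most $c-(c-1)\theta+\epsilon$. For $c=2$ and constant $\epsilon$ we get $2-\theta+\epsilon$ in time $\tilde O_m(n^{\lfloor m/2\rfloor+1})$.

\item[Matching Lower Bounds.]
Our main result is that these guarantees cannot be improved, even with much more time. It is an unconditional reduction (Theorem~\ref{thm:reduction}), which we first state as a consequence of the following hypothesis from~\cite{CGLRR19}; see also~\cite{AHVW16}.

\begin{hypothesis*}[BP-SETH]
For no $\delta>0$ can satisfiability of nondeterministic branching programs with $N$ variables and size $2^{N^{o(1)}}$ be decided in time $O(2^{(1-\delta)N})$.
\end{hypothesis*}

The choice of hypothesis matters, because refutations of ETH and SETH were announced in October 2026; see~\cite{Ope26b} and the account in~\cite{MIT26}. Those algorithms are for CNF formulas of fixed width. BP-SETH is a much weaker assumption, implied by the corresponding statement for polynomial-size formulas, and we know of no refutation of either. For randomized algorithms, the hypothesis should be read in its randomized form.

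Let $\Gap_m(\lambda,\gamma)$ be the problem of distinguishing $\cL\ge\lambda n$ from $\cL<\lambda^\gamma n$, given $m$ strings of length $n$.

\begin{theorem}\label{thm:hard}
Assume BP-SETH. For every real $\gamma>1$ there is a constant $D$ such that the following holds for all $m\ge\lfloor\gamma\rfloor(D+1)$ and $\lambda\in(0,1)$. No algorithm with running time $O(n^{m/\lfloor\gamma\rfloor-D})$ solves $\Gap_m(\lambda,\gamma)$, and none approximates the alignment distance of $m$ strings within a factor $\gamma$.
\end{theorem}

\begin{theorem}\label{thm:three}
Assume BP-SETH. Let $m\ge3$, $1<\gamma<9/8$, $\lambda\in(0,1)$ and $\delta>0$. No algorithm with running time $O(n^{m-1-\delta})$ solves $\Gap_m(\lambda,\gamma)$, and none approximates the alignment distance of $m$ strings within a factor $\gamma$.
\end{theorem}

Both theorems hold over an alphabet whose size depends only on $m$, $\lambda$ and $\gamma$. Combining the upper and lower bounds gives the whole trade-off.

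\begin{corollary}\label{cor:tight}
Assume BP-SETH and fix $\gamma>1$ and $\lambda\in(0,1)$. The best exponent of $n$ in the running time is $m/\lfloor\gamma\rfloor\pm O_\gamma(1)$, both for $\Gap_m(\lambda,\gamma)$ and for $\gamma$-approximating the alignment distance of $m$ strings.
\end{corollary}

Under BP-SETH, then, the question of Das and Saha has a negative answer, and the pseudorandom string cannot be dropped from their theorem. Moreover, for any fixed $\lambda$, improving the length $\lambda^cn$ of Theorem~\ref{thm:lcs} by a constant factor raises the exponent from about $m/c$ to about $m/(c-1)$. The same holds for the factor in Theorem~\ref{thm:align} at any fixed $\theta$.

\noindent\textbf{What remains open.} The constant $D$ grows as $\gamma$ approaches an integer from below, and we do not know whether it must. We also do not know a reduction from $k$-Orthogonal Vectors or $k$-Clique with fixed $k$. Our reduction does apply to cliques of logarithmic size, as explained after Theorem~\ref{thm:reduction}.
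\end{description}

\subsection{Technical Overview}

\paragraph*{Notation.} We write $\cL(s_1,\dots,s_m)$ for the length of the LCS. For strings of a common length $n$ we put $\rel(s_1,\dots,s_m)=\cL(s_1,\dots,s_m)/n$. For $S\subseteq[n]$, the string $s^S$ is the subsequence of $s$ at the positions in $S$, the vector $\one_S$ is the indicator of $S$, and $w(S)=\sum_{i\in S}w_i$. The notation $\tilde O_m$ hides factors that depend only on $m$ and factors polylogarithmic in $n/\epsilon$.

\subsubsection{Approximation through Fair Distributions over Alignments}

As in~\cite{DS21}, we view an alignment of a group as a set of positions of $s_1$. Das and Saha compute a short list of alignments of one group that overlap little, so that one of them meets the unknown optimum $S^*$ substantially. We use instead the distribution over alignments whose marginals $x_i$ maximize $\sum_i\ln x_i$. This is the proportionally fair point~\cite{Kel97}, and its optimality condition says that $\sum_{i\in S}1/x_i\le n$ for every alignment $S$ of the group. Hence the harmonic mean of $x$ over $S^*$ is at least $\lambda$. It follows that independent samples from $c-1$ groups retain, in expectation, a $\lambda^{c-1}$ fraction of $S^*$. The last group is then solved exactly. We approximate the fair point by Frank--Wolfe steps~\cite{FW56}, each of which is a weighted LCS computation.

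\subsubsection{Hardness through Shifts}

We encode an interactive proof in the strings. This follows Abboud and Rubinstein~\cite{AR18} and Chen, Goldwasser, Lyu, Rothblum and Rubinstein~\cite{CGLRR19}, who build on~\cite{AW09,ARW17}; multi-party protocols were used for inapproximability in~\cite{KLM19}. In the gadgets of~\cite{AR18,CGLRR19}, a string lists all possible messages of the prover, and an alignment uses one and discards the others. This makes the LCS a vanishing fraction of the length, so it says nothing about constant $\lambda$ or about alignment distance. We need choices that waste almost no symbols.

\paragraph{Step 1.} String $j$ lists its alternatives cyclically, several times over. An alignment chooses a shift $t_j$ at negligible cost, and then uses \emph{every} alternative in turn: at time $u$, string $j$ presents alternative $u+t_j$. The price is that string $j$, which we think of as a player, learns nothing about $t_j$. We call the resulting model a shift game.

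\paragraph{Step 2.} We show that the players can jointly test linear equations on their private values, one equation for each large group of players. If all tests pass, the relative LCS is $\lambda$. If all fail, the players break up into about $c+1$ camps that disagree with each other, and the relative LCS drops to nearly $\lambda^{c+1}$. Secret sharing~\cite{Sha79} lets a player agree with the others without knowing their values.

\paragraph{Step 3.} The first shifts are a Reed--Solomon encoding of a satisfying assignment, which any $q\approx m/c$ players determine. Each large group verifies the assignment by the sum-check protocol~\cite{LFKN92}, with the prover's messages held in secret-shared form, as in~\cite{BBCGI19}. All checks become linear tests. The first shifts carry $N$ bits in total and everything else carries $o(N)$ bits, so the strings have length $2^{N/(q-1)+o(N)}$.

\paragraph*{Organization} Section~\ref{sec:alg} contains the algorithms and Section~\ref{sec:hard} the lower bounds. Appendix~\ref{sec:alphabet} reduces the alphabet to constant size.

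\section{Improved Approximation for Multi-sequence LCS and Alignment Distance}\label{sec:alg}

In this section we prove Theorems~\ref{thm:lcs} and~\ref{thm:align}. Put $g=\lceil(m-1)/c\rceil$ and cover $s_2,\dots,s_m$ by $c$ groups of exactly $g$ strings, allowing repetitions. Let $\cF_k$ be the family of sets $S\subseteq[n]$ such that $s_1^S$ is a subsequence of every string in group $k$. Then $\cL$ is the largest size of a set in $\cF_1\cap\dots\cap\cF_c$.

Each $\cF_k$ is closed under taking subsets. Therefore the convex hull $\conv(\cF_k)$ of its indicator vectors is closed under decreasing coordinates to nonnegative values. We first describe two subroutines for a single family $\cF=\cF_k$, whose group we denote by $r_1,\dots,r_g$.

\subsection{Finding a Heavy Alignment}

The second part of the next lemma indexes the dynamic program by value, in the spirit of Hirschberg~\cite{Hir77}.

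\begin{lemma}\label{lem:dp}
Let $w_1,\dots,w_n\ge0$ be weights.
\begin{enumerate}
\item A set $S\in\cF$ of maximum weight can be found in time $\tilde O_m(n^{g+1})$.
\item If the weights are integers and $W\ge1$ is an integer, then in time $\tilde O_m(Wn^g)$ we can find $S\in\cF$ with $w(S)\ge W$ or report that there is none.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is the usual dynamic program for the $g+1$ strings, in which aligning $s_1[i]$ earns $w_i$.

For the second, let $F(i_0,\dots,i_{g-1};v)$ be the least $i$ for which some $S\subseteq[i_0]$ with $w(S)\ge v$ makes $s_1^S$ a subsequence of $r_1[1,i_1],\dots,r_{g-1}[1,i_{g-1}]$ and of $r_g[1,i]$. It is $\infty$ if there is no such $i$. The value is $0$ when $v\le0$, and it is $\infty$ when $v>0$ and some index is $0$. Otherwise it is the minimum of the following candidates:
\begin{itemize}
\item the $g$ entries obtained by decreasing one of $i_0,\dots,i_{g-1}$ by one;
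\item if $s_1[i_0]=r_1[i_1]=\dots=r_{g-1}[i_{g-1}]$, the first occurrence of this letter in $r_g$ after position $F(i_0-1,\dots,i_{g-1}-1;v-w_{i_0})$.
\end{itemize}
Indeed, a solution either omits one of the $g$ last positions or uses them all for its last letter. There are $O_m(Wn^g)$ entries with $1\le v\le W$, and each needs one binary search. We recover $S$ by backtracking from $F(n,\dots,n;W)$.
\end{proof}

\subsection{Finding a Fair Fractional Alignment}

Algorithm~\ref{alg:fair} takes a guess $\ell\in[n]$ for $\cL$ and an accuracy $\delta\le1/3$, the reciprocal of an integer. Throughout,
\[
\mu=\ell/n,\qquad \eta=\delta^2\mu,\qquad \kappa=\delta\eta/4 .
\]

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\STATE $x\gets0$; \ $W\gets\lceil(1+\delta)\ell/\delta\rceil$
\LOOP
\STATE $w_i\gets\lfloor\mu/(\delta(x_i+\eta))\rfloor$ for all $i\in[n]$
\STATE look for $S\in\cF$ with $w(S)\ge W$; if there is none, \textbf{return} $x$
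\STATE $x\gets(1-\kappa)x+\kappa\one_S$
\STATE round each coordinate of $x$ down to a multiple of $\kappa\delta\eta/4$
\ENDLOOP
\end{algorithmic}
\caption{FairPoint$(\cF,\ell,\delta)$}
\label{alg:fair}
\end{algorithm}

\begin{lemma}\label{lem:fair}
Algorithm~\ref{alg:fair} runs in time $\tilde O_m(\delta^{-5}n^{g+1})$ and returns a point $x\in\conv(\cF)$ such that
\begin{equation}\label{eq:fair}
\sum_{i\in S}\frac1{x_i+\eta}\le(1+3\delta)n\qquad\text{for all $S\in\cF$ with $|S|\le2\ell$.}
\end{equation}
\end{lemma}

\begin{proof}
Both updates keep $x$ in $\conv(\cF)$. At termination every $S\in\cF$ has $w(S)<(1+\delta)\ell/\delta$. So the sum in~\eqref{eq:fair} is at most $\frac\delta\mu(w(S)+|S|)\le(1+\delta)n+2\delta n$.

To bound the number of iterations, consider $\Phi(x)=\sum_i\ln(x_i+\eta)$. A set found in line~4 satisfies $\sum_{i\in S}1/(x_i+\eta)\ge\frac\delta\mu W\ge(1+\delta)n$. After line~5, the new value of $x_i+\eta$ is at least $(1-\kappa)(x_i+\eta+\kappa\one_S(i))$. We have $\ln(1-\kappa)\ge-\kappa(1+\delta/4)$, and $\ln(1+z)\ge(1-\delta/8)z$ for $0\le z\le\kappa/\eta=\delta/4$. Thus line~5 increases $\Phi$ by at least
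\[
n\ln(1-\kappa)+\sum_{i\in S}\ln\Bigl(1+\frac{\kappa}{x_i+\eta}\Bigr)
\ge\kappa n\Bigl((1-\tfrac\delta8)(1+\delta)-1-\tfrac\delta4\Bigr)\ge\frac{\kappa\delta n}2 .
\]
Line~6 decreases $\Phi$ by at most $\kappa\delta n/4$. Since $\Phi$ ranges over an interval of length $n\ln(1+1/\eta)$, there are $\tilde O(1/(\kappa\delta))=\tilde O(\delta^{-4}n/\ell)$ iterations. Each takes time $\tilde O_m(\ell n^g/\delta)$ by Lemma~\ref{lem:dp}.
\end{proof}

\subsection{Algorithm for a Common Subsequence of Length $(1-\epsilon)\lambda^cn$}

We set $\delta=1/\lceil7c^2/\epsilon\rceil$, run Algorithm~\ref{alg:main} for every power of two $\ell\le n$, and keep the longest output.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\STATE $x^k\gets\text{FairPoint}(\cF_k,\ell,\delta)$ for $k=1,\dots,c-1$
\FOR{$k=c,c-1,\dots,1$}
\STATE $w_i\gets\prod_{j<k}x^j_i\cdot\prod_{j>k}\one_{S_j}(i)$ for all $i\in[n]$
\STATE $S_k\gets$ a set in $\cF_k$ of maximum weight
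\ENDFOR
\RETURN $s_1^{S_1\cap\dots\cap S_c}$
\end{algorithmic}
\caption{FairAlign$(s_1,\dots,s_m,\ell,\delta)$}
\label{alg:main}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:lcs}]
The output is a common subsequence, and Lemmas~\ref{lem:dp} and~\ref{lem:fair} give the running time. Suppose $\lambda>0$. Fix $S^*\in\bigcap_k\cF_k$ of size $\lambda n$, and consider the run with $\ell\le|S^*|\le2\ell$.

Let $\Psi_k$ be the weight of $S_k$ when it is chosen. For $k<c$, the weights used in step $k$ satisfy $\sum_iw_ix_i^k=\Psi_{k+1}$. As $x^k\in\conv(\cF_k)$, we get $\Psi_k\ge\Psi_{k+1}$. Hence
\[
|S_1\cap\dots\cap S_c|=\Psi_1\ge\Psi_c\ge\sum_{i\in S^*}\prod_{k<c}x_i^k .
\]

Fix $k<c$. A position $i\in S^*$ with $x_i^k<\delta\mu$ contributes at least $1/(2\delta\mu)$ to~\eqref{eq:fair}, so there are at most $2\delta\mu(1+3\delta)n\le4\delta|S^*|$ such positions. Removing them for all $k<c$ leaves a set $S'$ with $|S'|\ge(1-4c\delta)\lambda n$. On $S'$ we have $\eta\le\delta x_i^k$, and so
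\[
\sum_{i\in S'}\frac1{x_i^k}\le(1+\delta)(1+3\delta)n\le(1+5\delta)n .
\]
The inequalities between the arithmetic, geometric and harmonic means now give
\[
\sum_{i\in S'}\prod_{k<c}x_i^k\ge|S'|\prod_{k<c}\Bigl(\prod_{i\in S'}x_i^k\Bigr)^{1/|S'|}
\ge|S'|\Bigl(\frac{|S'|}{(1+5\delta)n}\Bigr)^{c-1}\ge(1-4c^2\delta-5c\delta)\lambda^cn .
\]
This is at least $(1-7c^2\delta)\lambda^cn\ge(1-\epsilon)\lambda^cn$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:align}]
We return the better of two alignments. The first comes from Theorem~\ref{thm:lcs} with accuracy $\epsilon^2/c^2$. Its cost is at most $(1-(1-\theta)^c+\epsilon^2/c^2)n$, which suffices when $\theta\ge\epsilon/c^2$. The second is the intersection of largest sets of $\cF_1,\dots,\cF_c$. Its cost is at most $c\theta n\le(1-(1-\theta)^c+\binom c2\theta^2)n$, which suffices when $\theta<\epsilon/c^2$.
\end{proof}

\section{Hardness of Approximation for Multi-sequence LCS and Alignment Distance}\label{sec:hard}

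A \emph{nondeterministic branching program} is a directed acyclic graph with a source and a sink, in which each edge is either unlabelled or labelled by a literal. An \emph{accepting path} for an assignment is a source--sink path all of whose literals are true. The program is satisfiable if some assignment has an accepting path. Its \emph{size} is the number of edges, and its \emph{length} is the largest number of edges on a path. We prove the following reduction.

\begin{theorem}\label{thm:reduction}
For every $\gamma>1$ there is an integer $r\ge1$ with the following property. Let $\lambda\in(0,1)$, and let the integers $m,q\ge3$ satisfy
\[
\text{\rm(i)}\ \ m\ge\lfloor\gamma\rfloor(q+2r)+r\qquad\text{or}\qquad\text{\rm(ii)}\ \ m=q\ \text{ and }\ \gamma<9/8 .
\]
Suppose that $\Gap_m(\lambda,\gamma)$, over an alphabet of sufficiently large constant size, can be solved in time $O(n^\beta)$ with $\beta\ge1$. Then satisfiability of nondeterministic branching programs with $N$ variables, size at most $2^a$ and length at most $2^b$, where $\log_2N\le b\le a$ and $ab^2=o(N)$, can be decided in time $2^{\beta N/(q-1)+o(N)}$.
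\end{theorem}

The theorem covers all programs of size $2^{N^{1/4}}$. It also covers the search for a clique of size $k=\Theta(\log\nu)$ in a $\nu$-vertex graph. There $N=k\lceil\log_2\nu\rceil$ bits name the vertices, and checking each pair by a decision tree gives $a=O(\sqrt N)$ and $b=O(\log N)$. So any constant-factor approximation of alignment distance in time $n^{o(m)}$ would find such cliques in time $\nu^{\alpha\log\nu}$ for every $\alpha>0$.

\begin{proof}[Proof of Theorems~\ref{thm:hard} and~\ref{thm:three} and Corollary~\ref{cor:tight} from Theorem~\ref{thm:reduction}]
Let $c=\lfloor\gamma\rfloor$ and fix $\gamma_1\in(\gamma,c+1)$. For Theorem~\ref{thm:three}, take also $\gamma_1<9/8$. An algorithm for $\Gap_m(\lambda,\gamma)$ solves $\Gap_m(\lambda,\gamma_1)$. For a small enough constant $\theta$ we have $1-(1-\theta)^{\gamma_1}>\gamma\theta$, so a $\gamma$-approximation of $\cA$ solves $\Gap_m(1-\theta,\gamma_1)$. It therefore suffices to apply Theorem~\ref{thm:reduction} to $\gamma_1$.

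Case~(ii) gives Theorem~\ref{thm:three}. For Theorem~\ref{thm:hard}, put $D=3r+3$ and $q=\lfloor(m-r)/c\rfloor-2r$. Then (i) holds, and $\beta=m/c-D$ satisfies $1\le\beta\le q-2$. An $O(n^\beta)$-time algorithm would thus refute BP-SETH.

It remains to prove the upper bounds in the corollary. If $c=1$ or $m\le c$, we use the exact algorithm. Otherwise we apply Theorem~\ref{thm:lcs} with $\epsilon=n^{-c}/2$, which takes time $n^{m/c+O(c)}$. The output length is an integer, and it is at least $\cL^c/n^{c-1}-n^{1-c}/2$. Hence it is at least $\cL^c/n^{c-1}$. This solves $\Gap_m(\lambda,\gamma)$, and it leaves at most $c\cA$ symbols of each string unaligned.
\end{proof}

The rest of the section proves Theorem~\ref{thm:reduction}. Constants in $O(\cdot)$ may depend on $m$, $\lambda$ and $\gamma$.

\subsection{Simulating Shift Games by Strings}

\begin{definition}[Shift game]
A shift game has $m$ players, a prover and $R$ rounds. Each round has a modulus $K$ and is either public or private. In a \emph{public} round, all players receive the same uniformly random element of $\Z_K$. In a \emph{private} round, player $j$ receives an element $x_j\in\Z_K$. The prover sees the entire history and controls the $x_j$ in one of two ways.
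\begin{itemize}
\item A \emph{shifting} prover picks $t_1,\dots,t_m\in\Z_K$. Then a uniformly random $u\in\Z_K$ is drawn, and $x_j=u+t_j$.
\item A \emph{free} prover picks $x_1,\dots,x_m$ directly.
\end{itemize}
The \emph{view} of a player is the sequence of elements it received. At the end, each player outputs a string in $\Sigma^L$ that is a function of its view. The payoff is $\rel$ of the $m$ outputs. We write $\val_{\rm shift}$ and $\val_{\rm free}$ for the largest expected payoffs that the two kinds of prover can achieve.
\end{definition}

\begin{lemma}\label{lem:sim}
Consider a shift game with moduli $K_1,\dots,K_R$, and let $M\ge1$ be an integer. There are strings $S_1,\dots,S_m$ of a common length at most $LM^{2R}\prod_iK_i$, over an alphabet of size at most $|\Sigma|M^R\prod_{i\text{ public}}K_i$, such that
\[
\val_{\rm shift}-R/M\ \le\ \rel(S_1,\dots,S_m)\ \le\ \val_{\rm free}+mR/M .
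\]
The string $S_j$ depends only on the output function of player $j$, and each of its letters can be computed with one evaluation of that function.
\end{lemma}

\begin{proof}
We use induction on $R$; for $R=0$ we take the outputs. Let $K=K_1$. Let $s_j(x)$ be the string that the induction hypothesis gives for player $j$ when its first element is fixed to $x$. These strings have a common length $L'$ and a common alphabet. For any $x_1,\dots,x_m$, the tuple $(s_j(x_j))_j$ satisfies the lemma for the game that remains after the players receive $x_1,\dots,x_m$. We write $s^{(k)}$ for the string $s$ with every letter tagged by $k$.

If the first round is public, put $S_j=s_j(0)^{(0)}\cdots s_j(K-1)^{(K-1)}$. Letters with different tags do not match, so $\rel(S_1,\dots,S_m)=\E_x\rel(s_1(x),\dots,s_m(x))$, as required.

If the first round is private, define
\[
B_j(x)=s_j(x)^{(1)}s_j(x)^{(2)}\cdots s_j(x)^{(M)},\qquad S_j=\bigl(B_j(0)B_j(1)\cdots B_j(K-1)\bigr)^M ,
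\]
where the outer power denotes repetition. Thus $S_j$ consists of $KM$ \emph{blocks}, each made of $M$ \emph{pieces} of length $L'$. It suffices to show that
\begin{equation}\label{eq:shift}
\max_{t}\E_u\rel\bigl((s_j(u+t_j))_j\bigr)-\frac1M\ \le\ \rel(S_1,\dots,S_m)\ \le\ \max_x\rel\bigl((s_j(x_j))_j\bigr)+\frac mM .
\end{equation}

For the left inequality, take $0\le t_j<K$ and number the blocks from $0$. For each $u=0,\dots,(M-1)K-1$, align the blocks numbered $u+t_j$ in the strings $S_j$, piece by piece. This achieves $1-1/M$ times the expectation in~\eqref{eq:shift}.

For the right inequality, fix an alignment of $S_1,\dots,S_m$. Call a piece of $S_1$ \emph{split} if, for some $j$, its aligned letters go to more than one block of $S_j$. Along the alignment, the block number in $S_j$ increases fewer than $KM$ times. So at most $mKM$ of the $KM^2$ pieces of $S_1$ are split, and they contribute at most $m/M$. The aligned letters of any other piece go to a single block of each $S_j$. Since they carry the same tag, they go to a single piece of that block. Their number is therefore at most $L'\max_x\rel((s_j(x_j))_j)$.
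\end{proof}

\subsection{Turning Linear Tests into a Gap}\label{sec:gadget}

Let $h\ge2$ be a constant, to be chosen in Lemma~\ref{lem:sound}, and let $p>h^m$ be a prime. Let $\Pi$ be the set of all simple directed cycles with at least $q$ vertices in the complete graph on $[m]$. Suppose that player $j$ holds a value $y_{j,\pi}\in\F_p$ for each cycle $\pi\in\Pi$ through $j$, and let $y_j$ be the list of these values. We call $\pi$ \emph{balanced} if $\sum_{j\in\pi}y_{j,\pi}=0$. We construct one set for each player, so that the union is small when all cycles are balanced and large when none is.

\paragraph{Construction.} Let $\Omega=[h]^m$, and identify its elements with distinct nonzero elements of $\F_p$. Player $j$ \emph{sees} $\omega\in\Omega$ if $\omega_j=1$. The number of points seen by at least one player is $Y=h^m-(h-1)^m$. For a pair or an arc $e$ with ends $i$ and $j$, let $\Omega_e$ be the set of points seen by both $i$ and $j$. Any third player sees exactly $d=h^{m-3}$ points of $\Omega_e$.

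Let $V$ be the space of all tuples $f=(f_{\pi,e})$, indexed by $\pi\in\Pi$ and the arcs $e$ of $\pi$, with the following two properties. Each $f_{\pi,e}\in\F_p[X]$ has degree at most $d$, and $f_{\pi,e}(0)$ depends only on $\pi$. This is a vector space of constant dimension over $\F_p$.

Given $y_j$ and $f\in V$, player $j$ assigns a label $\lab_j(\omega)$ to each point $\omega$ it sees. The label is a vector with one coordinate for each pair $(\pi,e)$ with $\omega\in\Omega_e$. That coordinate equals
\[
f_{\pi,e}(\omega)+y_{j,\pi}\ \text{ if $j$ is the tail of $e$},\qquad f_{\pi,e}(\omega)\ \text{ otherwise.}
\]
Put $U_j(y_j,f)=\{(\omega,\lab_j(\omega)):j\text{ sees }\omega\}$. These sets have size $h^{m-1}$ and lie in a universe of size $p^{O(1)}$. The size of the union of the players' sets is the sum, over $\omega$, of the number of distinct labels given to $\omega$.

\begin{lemma}\label{lem:complete}
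If every cycle in $\Pi$ is balanced, there are $f^1,\dots,f^m\in V$ such that $|\bigcup_jU_j(y_j,f^j+v)|=Y$ for every $v\in V$.
\end{lemma}

\begin{proof}
Fix $\pi$. Since $\pi$ is balanced, there are values $\sigma_1,\dots,\sigma_m\in\F_p$ with $\sigma_j=\sigma_i+y_{i,\pi}$ for every arc $(i,j)$ of $\pi$; the values off the cycle are arbitrary. For a player $l$ and an arc $e=(i,j)$ of $\pi$, define $f^l_{\pi,e}$ as follows. If $l\in\{i,j\}$, it is the constant $\sigma_l$. Otherwise it is the polynomial of degree at most $d$ that equals $\sigma_l$ at $0$ and equals $\sigma_j$ at the $d$ points of $\Omega_e$ that $l$ sees.

Doing this for all $\pi$ gives $f^l\in V$. Every player who sees a point $\omega\in\Omega_e$ has the value $\sigma_j$ in coordinate $(\pi,e)$ of its label. Adding $v$ changes this value by $v_{\pi,e}(\omega)$ for all of them. So each point seen by some player gets exactly one label.
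\end{proof}

For the converse we need a simple fact about graphs.

\begin{lemma}\label{lem:dfs}
Let $G$ be a graph with at least $r$ vertices and no cycle of length $q$ or more. Then $G$ has a set of $r$ vertices that, together with its neighbours, has at most $q+2r$ vertices.
\end{lemma}

\begin{proof}
Take a depth-first search forest of $G$ and attach its roots to an extra root. Let $v$ be a deepest node with at least $r$ proper descendants. The subtree of each child of $v$ has at most $r$ vertices, so some union $A$ of these subtrees has $r\le|A|<2r$. Every edge of $G$ joins a vertex to one of its ancestors. That ancestor is fewer than $q$ levels higher, since otherwise the edge would close a long cycle. So all neighbours of $A$ outside $A$ lie among $v$ and its $q-1$ nearest ancestors. Any $r$ vertices of $A$ will do.
\end{proof}

\begin{lemma}\label{lem:sound}
There is $r=r(\gamma)$ such that, in both cases of Theorem~\ref{thm:reduction}, there are constants $h\ge2$ and $\gamma'>\gamma$ with the following property. If no cycle in $\Pi$ is balanced, then $|\bigcup_jU_j(y_j,f^j)|\ge\gamma'Y$ for all $f^1,\dots,f^m\in V$.
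\end{lemma}

\begin{proof}
Let $G$ be the graph on $[m]$ in which $i$ and $j$ are adjacent if $\lab_i$ and $\lab_j$ agree at more than $d$ points of $\Omega_{\{i,j\}}$. We claim that $G$ has no cycle of length $q$ or more. Otherwise, orient such a cycle to get $\pi\in\Pi$, and let $\sigma_j$ be the common constant term of the polynomials $f^j_{\pi,e}$. For each arc $e=(i,j)$ of $\pi$, the polynomials $f^i_{\pi,e}+y_{i,\pi}$ and $f^j_{\pi,e}$ agree at more than $d$ points, so they are equal. Hence $\sigma_i+y_{i,\pi}=\sigma_j$. Summing over the arcs shows that $\pi$ is balanced, a contradiction.

\emph{Case (ii).} Take $h=2$ and $\gamma'=9/8$. The graph $G$ has no Hamiltonian cycle, so some two players are not adjacent. Their labels differ at $2^{m-2}-d=2^{m-3}$ points or more. The union thus has size at least $Y+2^{m-3}\ge9Y/8$.

\emph{Case (i).} Let $c=\lfloor\gamma\rfloor$, fix $\gamma'\in(\gamma,c+1)$, and set
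\[
\epsilon=1-\frac{\gamma'}{c+1},\qquad C=\Bigl\lceil\ln\frac{2(c+1)}\epsilon\Bigr\rceil,\qquad h=\Bigl\lceil\frac{(c+1)^2C^2}\epsilon\Bigr\rceil,\qquad r=Ch .
\]
Apply Lemma~\ref{lem:dfs} $c$ times, each time deleting the set found and its neighbours. At least $r$ vertices remain. This gives disjoint sets $A_0,\dots,A_c$ of size $r$, with no edge of $G$ between two of them.

Choose $\omega\in\Omega$ uniformly. Each player sees it independently with probability $1/h$. So the probability that, for some $k$, no player of $A_k$ sees $\omega$ is at most $(c+1)e^{-C}\le\epsilon/2$. Two non-adjacent players both see $\omega$ and give it the same label with probability at most $d/h^m=h^{-3}$. This happens for some two players from different sets with probability at most $\binom{c+1}2r^2h^{-3}\le\epsilon/2$. When neither event occurs, $\omega$ gets at least $c+1$ distinct labels. The union therefore has size at least $(1-\epsilon)(c+1)h^m=\gamma'h^m\ge\gamma'Y$.
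\end{proof}

\paragraph{From sets to strings.} Identify the universe with a subset of a prime field $\F_P$, where $p\le P\le p^{O(1)}$, and fix $Z\subseteq\F_P$. For a set $U$, define a string $w_j(U)$ whose positions are the polynomials $\phi\in\F_P[X]$ of degree less than $mh^{m-1}$, in a fixed order. The letter at position $\phi$ is $\phi$ itself if $\phi(U)\subseteq Z$. Otherwise it is a letter $\star_j$ that no other player uses.

The LCS of $w_1(U_1),\dots,w_m(U_m)$ consists of exactly those $\phi$ that map $\bigcup_jU_j$ into $Z$. The values of a random $\phi$ at any $mh^{m-1}$ points are independent and uniform. So, for sets of size $h^{m-1}$,
\begin{equation}\label{eq:union}
\rel\bigl(w_1(U_1),\dots,w_m(U_m)\bigr)=\bigl(|Z|/P\bigr)^{|U_1\cup\dots\cup U_m|}.
\end{equation}
These strings have length $p^{O(1)}$.

\subsection{Verifying a Branching Program with Linear Tests}

Let $\mathcal B$ be a program as in Theorem~\ref{thm:reduction}. Write $\#\mathcal B(z)$ for the number of accepting paths of an assignment $z$.

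\begin{lemma}\label{lem:protocol}
Let $p>N^2$ be a prime. There is a sequence of rounds, at the end of which player $j$ computes $y_j$ from its view in time $2^{O(a)}p^{O(1)}$, with the following properties.
\begin{enumerate}
\item The first round is private and has modulus $O(2^{N/(q-1)})$. It is followed by $O(ab)$ rounds of modulus $p$.
\item If $\#\mathcal B(z)\not\equiv0\pmod p$ for some $z$, then a shifting prover can make all cycles in $\Pi$ balanced with probability $1$.
\item If $\mathcal B$ is unsatisfiable, then against any free prover, the probability that some cycle in $\Pi$ is balanced is $O(ab/p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We describe the first round, then an ordinary interactive proof for each cycle, and finally its implementation by shifts.

\paragraph{Encoding the assignment.} Let $k=\lceil N/(q-1)\rceil$. After adding dummy variables, an assignment $z$ is a list of integers $z_1,\dots,z_{q-1}\in[0,2^k)$. Let $\Delta=\prod_{1\le i<j\le m}(j-i)$. The first round has modulus $K=\Delta2^k$, and the honest prover uses the shifts $t_j=\sum_{i=1}^{q-1}z_ij^i$. Let $x_j\in[0,K)$ be the integer that player $j$ receives.

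Fix $\pi\in\Pi$ and a set $J$ of $q$ of its vertices. By Lagrange interpolation there are integer constants $\alpha_{ij}$ such that, for every polynomial $F$ of degree less than $q$, the sum $\sum_{j\in J}\alpha_{ij}F(j)$ is $\Delta$ times the coefficient of $X^i$ in $F$. Define the \emph{decoded assignment} $\tilde z$ by
\[
\tilde z_i=\lfloor\sigma_i/\Delta\rfloor\bmod2^k,\qquad\text{where }\sigma_i=\sum_{j\in J}\alpha_{ij}x_j\quad(1\le i<q).
\]
For the honest prover, $x_j\equiv F(j)\pmod K$ with $F(X)=u+\sum_iz_iX^i$. Then $\sigma_i\equiv\Delta z_i\pmod K$, and so $\tilde z=z$. For any other prover, $\tilde z$ is still some assignment.

Bit $l$ of $\tilde z_i$ is determined by $\lfloor\sigma_i/2^l\rfloor\bmod2\Delta$. This residue can be computed in one scan of the bits of the $x_j$, from the least significant end, with constant memory: keep the bounded carry up to position $l$, and a residue modulo $2\Delta$ from then on. Replace each labelled edge of $\mathcal B$ by such a deterministic test, of size $O(N)$. The result is a program over the bits of $(x_j)_{j\in J}$ with exactly $\#\mathcal B(\tilde z)$ accepting paths. Its nodes can be named by $\{0,1\}^{a'}$ and its length is at most $2^{b'}$, where $a'=O(a)$ and $b'=O(b)$.

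Remove any edges leaving the sink and give the sink an unlabelled loop. Let $Q$ be the matrix over $\F_p$ that counts, for each ordered pair of nodes, the edges between them that are unlabelled or have a true label. Then
\[
Q^{2^{b'}}(\text{source},\text{sink})=\#\mathcal B(\tilde z)\bmod p\qquad\text{and}\qquad Q=\sum_{j\in J}Q_j .
\]
Here $Q_j$ counts the edges labelled by a bit of $x_j$, and the unlabelled edges are assigned to one fixed player of $J$. Player $j$ knows $Q_j$.

\paragraph{The interactive proof.} This is the standard protocol for repeated squaring~\cite{LFKN92,Sha92,GKR15}. For a matrix $H$, let $\widehat H:\F_p^{a'}\times\F_p^{a'}\to\F_p$ be its multilinear extension. We have
\begin{equation}\label{eq:square}
\widehat{H^2}(\mathbf u,\mathbf v)=\sum_{\mathbf w\in\{0,1\}^{a'}}\widehat H(\mathbf u,\mathbf w)\,\widehat H(\mathbf w,\mathbf v),
\end{equation}
because both sides are multilinear and they agree on Boolean inputs.

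The prover first sends $\tau,\tau'\in\F_p$, and the verifier checks that $\tau\tau'=1$. The initial claim is that $\widehat{Q^{2^{b'}}}(\text{source},\text{sink})=\tau$. Each of $b'$ phases turns a claimed value of $\widehat{H^2}(\mathbf u,\mathbf v)$ into a claimed value of $\widehat H$ at one point, as follows.
\begin{enumerate}
\item For $i=1,\dots,a'$, the prover sends the coefficients of a polynomial $g_i$ of degree at most $2$. It should be the sum in~\eqref{eq:square} with $w_1,\dots,w_{i-1}$ fixed to $r_1,\dots,r_{i-1}$, with $w_i=X$, and with only the remaining coordinates summed. The verifier checks that $g_i(0)+g_i(1)$ is the currently claimed value. A public coin $r_i\in\F_p$ is drawn, and the claimed value becomes $g_i(r_i)$.
\item Let $\mathbf r=(r_1,\dots,r_{a'})$. The prover sends a polynomial $g$ of degree at most $2a'$. It should be the restriction of $\widehat H$ to the line $X\mapsto(1-X)(\mathbf u,\mathbf r)+X(\mathbf r,\mathbf v)$. The verifier checks that $g(0)g(1)=g_{a'}(r_{a'})$. A public coin $r'\in\F_p$ is drawn. The new claim is that $\widehat H$ has the value $g(r')$ at the point of the line with $X=r'$.
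\end{enumerate}
After the last phase, the claim concerns $\widehat Q$ at a point $(\mathbf u,\mathbf v)$ that depends only on the coins. The final check is that the claimed value equals $\sum_{j\in J}\widehat{Q_j}(\mathbf u,\mathbf v)$.

If $\#\mathcal B(\tilde z)\not\equiv0\pmod p$, the honest prover passes all checks. Suppose instead that $\#\mathcal B(\tilde z)=0$. Then either the first check fails or the initial claim is false. Whenever the current claim is false and the next check passes, the polynomial sent is not the correct one. The following claim is then false, except with probability at most the degree bound divided by $p$. So all checks pass with probability at most $4a'b'/p$. The protocol has $O(ab)$ symbols, coins and checks.

\paragraph{Implementation by shifts.} Coins are public rounds. Fix three players $j_0,j_1,j_2$ of $\pi$. To send a symbol $\tau$, the honest prover uses a private round of modulus $p$. It gives these three players the shifts $0,\tau,2\tau$, and all other players the shift $0$.

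For an arbitrary prover, let $\xi_0,\xi_1,\xi_2$ be the elements that the three players receive. We \emph{define} the symbol sent to be $\tau=\xi_1-\xi_0$, and we add the check $\xi_0-2\xi_1+\xi_2=0$. If these additional checks hold, then $\xi_i=\xi_0+i\tau$, and any two symbols $\tau,\tau'$ satisfy
\begin{equation}\label{eq:product}
\tau\tau'=\tfrac12\bigl(\xi_0\xi_0'-2\xi_1\xi_1'+\xi_2\xi_2'\bigr).
\end{equation}
This is the familiar multiplication of shared secrets~\cite{BGW88}.

Every check of the interactive proof is an equation of degree at most $2$ in the symbols, with coefficients determined by the coins. The final check also contains the terms $\widehat{Q_j}(\mathbf u,\mathbf v)$, each known to one player. In every check, replace products of two symbols by the right side of~\eqref{eq:product}, and single symbols by $\xi_1-\xi_0$. Now all checks, including the additional ones, have the form
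\[
\sum_{j\in\pi}\psi_{j,i}=0\qquad(i=1,\dots,I),
\]
where $I=O(ab)$ and $\psi_{j,i}$ is a function of the view of player $j$. They all hold if and only if the additional checks hold and the interactive proof accepts.

Finally, draw one more public coin $\zeta\in\F_p$ and set $y_{j,\pi}=\sum_i\zeta^i\psi_{j,i}$. If all checks hold, then $\pi$ is balanced. Otherwise $\sum_{j\in\pi}y_{j,\pi}$ is a nonzero polynomial in $\zeta$ of degree at most $I$, so $\pi$ is balanced with probability at most $I/p$.

We run this protocol for each of the constantly many cycles $\pi\in\Pi$ in turn, all sharing the same first round. For the honest prover, every cycle decodes $z$, which gives the second property. If $\mathcal B$ is unsatisfiable, every decoded assignment has no accepting path, and a union bound over $\Pi$ gives the third.
\end{proof}

\subsection{The Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
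Take $r$, $h$ and $\gamma'$ from Lemma~\ref{lem:sound}. Since $\gamma'>\gamma$, there is a rational constant $\rho\in(0,1)$ with
\[
\rho^Y>\lambda\qquad\text{and}\qquad\rho^{\gamma'Y}<\lambda^\gamma .
\]
We assume that $N$ is large. Any assignment has at most $2^{(a+1)2^b}$ accepting paths. So if $\#\mathcal B(z)\ne0$, then one of the first $(a+1)2^b+1$ primes above $N^2$ does not divide it. As $a\le N\le2^b$, these primes are at most $2^{O(b)}$. We build one instance for each such prime $p$.

\paragraph{The game.} Play the rounds of Lemma~\ref{lem:protocol}, which determine $y_1,\dots,y_m$. Then play $\dim V$ private rounds of modulus $p$. In a fixed basis of $V$, the elements that player $j$ receives in these rounds form a vector $f^j\in V$. Player $j$ outputs $w_j(U_j(y_j,f^j))$, where we choose $|Z|=\lceil\rho P\rceil$, so that $|Z|/P=\rho+o(1)$.

Suppose that $\#\mathcal B(z)\not\equiv0\pmod p$ for some $z$. A shifting prover first makes all cycles balanced. It then uses the coordinates of the vectors in Lemma~\ref{lem:complete} as shifts, so the players receive those vectors plus a common $v\in V$. By~\eqref{eq:union}, $\val_{\rm shift}\ge\rho^Y$.

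Suppose that $\mathcal B$ is unsatisfiable. Against any free prover, no cycle is balanced with probability $1-o(1)$. By Lemma~\ref{lem:sound} and~\eqref{eq:union}, $\val_{\rm free}\le\rho^{\gamma'Y}+o(1)$.

\paragraph{The strings.} The game has $R=O(ab)=o(N)$ rounds. Apply Lemma~\ref{lem:sim} with $M=N$, so that both error terms are $o(1)$. The strings have length at most
\[
O\bigl(2^{N/(q-1)}\bigr)\cdot(pN^2)^{O(ab)}=2^{N/(q-1)+O(ab^2)}=2^{N/(q-1)+o(N)} .
\]
The first round is private, so the alphabet has size $2^{O(ab^2)}=2^{o(N)}$. Each letter is computed in time $2^{o(N)}$.

Now apply Lemma~\ref{lem:alphabet} with a positive constant $\delta<\lambda^\gamma-\rho^{\gamma'Y}$. This makes the alphabet size constant, and it multiplies the length by $O(N)$. The final strings have $\rel\ge\lambda$ in the first case above and $\rel<\lambda^\gamma$ in the second.

We run the assumed algorithm on all $2^{o(N)}$ instances, and report that $\mathcal B$ is satisfiable if it accepts at least one. If $\mathcal B$ is satisfiable, some instance is a yes-instance. If not, all are no-instances. The total time is $2^{\beta N/(q-1)+o(N)}$. For a bounded-error algorithm, we repeat each call $O(N)$ times and take the majority.
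\end{proof}

\appendix

\section{Reducing the Alphabet to Constant Size}\label{sec:alphabet}

We encode letters by words that have no long self-matching, a property introduced by Haeupler and Shahrasbi~\cite{HS17}. A related alphabet reduction for multi-sequence LCS appears in~\cite{BCK20}.

\begin{lemma}\label{lem:alphabet}
For all $m$ and $\delta>0$ there is a constant $k$ with the following property. Given an alphabet $\Sigma$ with at least two letters, in time $|\Sigma|^{O(1)}$ we can find words $e_\sigma\in[k]^L$ for $\sigma\in\Sigma$, where $L=\lceil\log_2|\Sigma|\rceil+1$, such that for any $s_1,\dots,s_m\in\Sigma^n$, replacing each letter $\sigma$ by $e_\sigma$ changes $\rel(s_1,\dots,s_m)$ by an amount in $[0,\delta]$.
\end{lemma}

\begin{proof}
Let $\delta'=\delta/(2m)$ and $k=\lceil8^{1/\delta'}\rceil$. We choose the words so that
\begin{enumerate}[label=(\alph*)]
\item $\cL(e_\sigma,e_{\sigma'})<\delta'L$ whenever $\sigma\ne\sigma'$, and
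\item every alignment of $e_\sigma$ with itself has fewer than $\delta'L$ pairs $(i,i')$ with $i\ne i'$.
\end{enumerate}
There are at most $4^L$ increasing matchings of $[L]$ with $[L]$. Fix one with $l=\lceil\delta'L\rceil$ pairs. It aligns a random word with a given word with probability $k^{-l}\le8^{-L}$. If it has no pair $(i,i)$, then its pairs form disjoint paths on $[L]$, because an increasing map has no cycle of length greater than one. In that case it also aligns a random word with itself with probability $k^{-l}$. Hence a random word violates (b), or violates (a) against some previously chosen word, with probability at most $|\Sigma|2^{-L}\le1/2$. So we can choose the words one at a time by exhaustive search.

The encoding clearly does not decrease $\rel$. Conversely, fix an alignment of the encoded strings. In string $j$, an aligned letter has an offset $i_j\in[L]$ inside the word that encodes some position $p_j\in[n]$. Call the letter \emph{bad for $j$} if $s_j[p_j]\ne s_1[p_1]$ or $i_j\ne i_1$. Along the alignment, the pair $(p_1,p_j)$ takes fewer than $2n$ values. By (a) and (b), each value accounts for fewer than $\delta'L$ letters that are bad for $j$. So at most $\delta nL$ letters are bad for some $j$.

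Among the remaining letters, those with a given common offset have strictly increasing positions $p_j$ in every string, and they satisfy $s_1[p_1]=\dots=s_m[p_m]$. They therefore define a common subsequence of $s_1,\dots,s_m$. Summing over the $L$ offsets, the alignment has at most $L\cdot\cL(s_1,\dots,s_m)+\delta nL$ letters.
\end{proof}

\end{document}
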